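\documentclass[12pt]{article}
\title{Symplectic Resolutions are Unirational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Ques}{Question}
\theoremstyle{definition}
\newtheorem{Exam}[Thm]{Example}

\def\cit{{\mathbb C}}
\def\ait{{\mathbb A}}
\def\pit{{\mathbb P}}
\def\0{{\mathcal O}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\cX{{\mathcal X}}
\def\cW{{\mathcal W}}
\def\cQ{{\mathcal Q}}
\def\cT{{\mathcal T}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\maketitle

{\em Abstract:}
We show that every conical symplectic resolution is unirational, as are all fibers of its universal Poisson deformation. As a symplectic variety, it is birational to the cotangent bundle of a unirational variety. It follows that the Gelfand--Kirillov property holds up to finite index for all of its quantizations, and holds exactly in dimension 4.\\

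{\em Classification:} 14E15, 14M20, 16S32

\section{Introduction}

All varieties are complex and irreducible, and all resolutions are projective morphisms.

\begin{Def}
(i) A {\em cone} is a normal affine variety $W=\Spec R$ with a grading $R=\bigoplus_{k\geq 0}R_k$, $R_0=\cit$. We let $\cit^*$ act so that $f(\lambda\cdot x)=\lambda^kf(x)$ for $f\in R_k$.

(ii) A {\em conical symplectic resolution} is a $\cit^*$-equivariant resolution $\pi:X\to W$ of a cone, together with an algebraic symplectic form $\omega$ on $X$ such that $\lambda^*\omega=\lambda^\ell\omega$ for some $\ell>0$.
\end{Def}

Fu and Namikawa \cite{FN} conjectured that the symplectic resolutions of a given singularity are finite in number, and that any two of them have a common smoothing. Namikawa proved both statements for cones (\cite{Na1}, \cite{Na2}). By recent work on Kaledin's conjecture (\cite{XZ}, \cite{Od}), cones are the local models of all symplectic singularities. The relation between two resolutions of one singularity is therefore well understood.

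Much less is known about which varieties $X$ occur, even up to birational equivalence. The familiar examples are rational, but the proofs use their explicit construction: the big cell of $G/P$, a torus with finitely many fixed points, or the reduction algorithm for quiver moduli \cite{Sc}. A general conical symplectic resolution comes with no such description, and it may have no continuous symmetry besides $\cit^*$. It is rationally connected by \cite{Zh}, because $\Proj R$ is of Fano type. Whether rational connectedness implies unirationality is a classical problem, whose answer is generally expected to be negative.\footnote{The preprint \cite{Ma} claims a positive answer. We have not verified that claim and do not use it.}

Our main result needs no assumption on $X$.\vspace{0.2cm}

{\bf Theorem (3.2)}. Let $X\to W$ be a conical symplectic resolution. Then $X$ is unirational, and so is every fiber of its universal Poisson deformation.\vspace{0.2cm}

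In particular $W$ admits a dominant polynomial map from an affine space of the same dimension (Corollary \ref{poly}). For surfaces such a map is given by Klein's invariants of the binary polyhedral groups.

The proof makes use of the non-uniqueness of crepant resolutions. Each resolution of a cone carries a rational fibration by affine spaces, and a flop can change this fibration. When there are enough flops, these fibrations have no common first integral. This part of the argument does not involve a symplectic form.\vspace{0.2cm}

{\bf Theorem (2.4)}. Let $V$ be a cone. Assume that every Weil divisor on $V$ becomes nef on some small resolution of $V$. Then $V$ is unirational.\vspace{0.2cm}

We apply this to the total space of the Poisson deformation of $W$. That space has enough small resolutions even when $W$ has only one symplectic resolution.

In Section 4 we turn to quantizations. Let $D_n$ be the skew field of fractions of the $n$-th Weyl algebra. The problem of Gelfand and Kirillov \cite{GK}, in the present setting, asks whether a quantization of $R$ has skew field of fractions $D_n$. Results of this kind are known for central reductions of enveloping algebras \cite{Co}, for finite W-algebras of type $A$ \cite{FMO}, and for symplectic reflection algebras of wreath products \cite{Go}. The original conjecture, in which the center is not specialized, is false \cite{Pr2}.\vspace{0.2cm}

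{\bf Theorem (4.3)}. Let $X\to\Spec R$ be a conical symplectic resolution of dimension $2n$. There is a unirational $n$-fold $B$ such that $X$ is symplectically birational to $T^*B$. For every filtered quantization $A$ of $R$, the skew field $\Frac A$ is a subfield of finite index in $D_n$.\vspace{0.2cm}

If $\dim X\leq 4$, or more generally if some symplectic torus action has a fixed locus of dimension at most 4, then $X$ is rational and $\Frac A\cong D_n$ (Corollary \ref{low}). We do not settle the following in general.

\begin{Ques}
Is every conical symplectic resolution rational?
\end{Ques}

Section 5 contains examples, one of which shows that a positive answer would need a further idea.

The main results that we take from the literature are the decomposition of Bia{\l}ynicki-Birula \cite{BB} and Namikawa's description of the flops of the total space \cite{Na2}. The composition of rational fibrations in Lemma \ref{chain} is an old device; compare Gromov's composed sprays \cite{Gr}, the orbit theorems of \cite{AFKKZ}, and the varieties with many cancellations of \cite{BKK}. Proposition \ref{darboux} is a form of the equivariant Darboux theorem for attracting cells, which is studied in \cite{BDMN}. When $X$ is the cotangent bundle of a projective manifold, a much stronger conclusion follows from the solution of the Campana--Peternell conjecture announced in \cite{JL}, which we do not use.

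\section{Flops of cones}

\begin{Lem}\label{chain}
Let $V$ be a variety with function field $K$. Let $(K_i)$ be a non-empty family of subfields containing $\cit$ such that $K$ is purely transcendental over each $K_i$. If $\bigcap_iK_i=\cit$, then $V$ is unirational.
\end{Lem}
\begin{proof}
We may assume that $V$ is affine. Write $K=K_i(z_1,\dots,z_{m_i})$. Translation of the $z_j$ defines a birational action $(y,a)\mapsto a\cdot y$ of the vector group $G_i=\cit^{m_i}$ on $V$, with field of invariants $K_i$. For each fixed $a\in G_i$, the action map is defined at $(y,a)$ for general $y$.

For a sequence of indices $w=(i_1,\dots,i_s)$, put $G_w=G_{i_1}\times\dots\times G_{i_s}$ and
$$\Phi_w:V\times G_w\dashrightarrow V,\qquad (x,a_1,\dots,a_s)\mapsto a_s\cdot(\cdots(a_1\cdot x)).$$
For general $x$, this map is defined at $(x,0)$ and has value $x$ there. Let $\Gamma_w\subset V\times V$ be the closure of the image of $(x,a)\mapsto(x,\Phi_w(x,a))$. It is irreducible and contains the diagonal. Setting the last parameter equal to $0$ shows that $\Gamma_w\subset\Gamma_{(w,i)}$ for every $i$.

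Choose $w$ so that $\Gamma=\Gamma_w$ has the largest possible dimension. Then $\Gamma_{(w,i)}=\Gamma$ for all $i$. Hence, for every $a\in G_i$ and for a general point $(x,y)\in\Gamma$, we have $(x,a\cdot y)\in\Gamma$. It follows that the kernel $I$ of
$$\cit[V]\otimes_\cit K\to\cit(\Gamma),\qquad e\otimes c\mapsto \mathrm{pr}_1^*e\cdot\mathrm{pr}_2^*c,$$
is a $K$-subspace which is stable under the action of all the $G_i$ on the factor $K$.

Suppose that $I\neq0$. Choose $f=\sum_{j=1}^re_j\otimes c_j\in I\setminus\{0\}$, with the $e_j$ linearly independent over $\cit$ and with $r$ minimal. We may assume that $c_1=1$. For $a\in G_i$, the element $(1\otimes a^*)f-f$ lies in $I$ and has fewer than $r$ terms, so it is zero. Therefore $c_j\in\bigcap_iK_i=\cit$ for all $j$. Then $f$ is a non-zero function on the first factor which vanishes on the diagonal. This is impossible.

So $I=0$ and $\Gamma=V\times V$. For general $x$, the map $\Phi_w(x,\cdot):G_w\dashrightarrow V$ is then dominant, and $G_w$ is an affine space.
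\end{proof}

The subfields will come from the following case of the theorem of Bia{\l}ynicki-Birula.

\begin{Lem}[\cite{BB}]\label{bb}
Let $Y$ be a smooth $\cit^*$-variety with an equivariant projective morphism to a cone. There is a unique component $F$ of $Y^{\cit^*}$ such that
$$Y^+=\{y\in Y\mid \lim_{\lambda\to0}\lambda\cdot y\in F\}$$
is open and dense in $Y$. The variety $F$ is smooth and projective, and it lies over the vertex. The limit map $p:Y^+\to F$ is a morphism. Zariski locally on $F$, it is equivariantly a product with a representation of $\cit^*$ having positive weights.
\end{Lem}

Here the projectivity of the morphism guarantees that all limits exist, and the fixed locus is projective because the vertex is the only fixed point of the cone. We call $F$ the {\em source} of $Y$. The field $\cit(Y)$ is purely transcendental over $p^*\cit(F)$.

A resolution is {\em small} if its exceptional locus has codimension at least 2.

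\begin{Lem}\label{lift}
The $\cit^*$-action on a cone $V$ lifts to every small resolution $Y\to V$.
\end{Lem}
\begin{proof}
We have $Y=\Proj\bigoplus_{k\geq 0}H^0(V,\0_V(kD))$, where $D$ is the image of a relatively ample divisor. The line bundle $\0(D)$ on $V_{\mathrm{reg}}$ admits a $\cit^*$-linearization. It has a non-zero section because $V$ is affine, and hence a non-zero homogeneous section. So $D$ is linearly equivalent to an invariant divisor, and the claim follows.
\end{proof}

\begin{Thm}\label{cone}
Let $V$ be a cone. Assume that for every Weil divisor on $V$ there is a small resolution on which its strict transform is nef over $V$. Then $V$ is unirational.
\end{Thm}
\begin{proof}
Let $Y_i\to V$ run through the small resolutions. By Lemmas \ref{bb} and \ref{lift}, each of them has a source $F_i$ and a limit map $p_i:Y_i^+\to F_i$. Put
$$K_i=p_i^*\cit(F_i)\subset\cit(Y_i)=\cit(V).$$
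By Lemma \ref{chain} it suffices to prove that $\bigcap_iK_i=\cit$.

Suppose that $f\in\bigcap_iK_i$ is not constant, and let $D$ be its divisor of zeros on $V$. Since $Y_i\to V$ is small, the strict transform $D_i$ of $D$ is the divisor of zeros of $f$ on $Y_i$. Choose $i$ so that $-D_i$ is nef over $V$, and write $f=p_i^*g$ with $g\in\cit(F_i)$.

The function $g$ is not constant and $F_i$ is projective, so the divisor of zeros $Z$ of $g$ is non-zero. As $p_i$ is smooth, we have $D_i|_{Y_i^+}=p_i^*Z$. As $F_i\subset Y_i^+$ is a section of $p_i$, this gives $D_i|_{F_i}=Z$. Hence $D_i\cdot C>0$ for a general complete intersection curve $C\subset F_i$. But $C$ is contracted to the vertex of $V$, which contradicts the choice of $i$.
\end{proof}

\section{Unirationality of symplectic resolutions}

Let $\pi:X\to W=\Spec R$ be a conical symplectic resolution of dimension $2n$, and put $\h=H^2(X,\cit)$. We need the following results of Namikawa.

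\begin{Thm}[\cite{Na1}, Section 5; \cite{Na2}, Section 2, Corollary 7 and its proof]\label{nam}
The universal Poisson deformation of $X$ is a smooth $\cit^*$-equivariant morphism $\cX\to\h$ with central fiber $X$, where linear functions on $\h$ have weight $\ell$. All its fibers $X_t$ are diffeomorphic to $X$. It factors through an equivariant crepant resolution $\Pi:\cX\to\cW$ of a cone $\cW$, and the following hold.

(i) The map $\Pi_t:X_t\to\cW_t$ is birational for every $t\in\h$, and it is an isomorphism for general $t$.

(ii) Every $\mathbb Q$-factorial terminalization of $\cW$ is smooth. The relative nef cones of these terminalizations cover $H^2(\cX,\mathbb R)$.
\end{Thm}

The terminalizations in (ii) are the universal Poisson deformations of the various symplectic resolutions of $W$, twisted by the elements of Namikawa's Weyl group. The cone $\cW$ is denoted by $\cX'$ in \cite{Na2}.

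\begin{Thm}\label{main}
The source $F$ of $X$ is unirational. Every fiber $X_t$, including $X_0=X$, is birational to $F\times\ait^{2n-\dim F}$ and is therefore unirational.
\end{Thm}
\begin{proof}
By Theorem \ref{nam} (i), the exceptional locus of $\Pi$ lies over a proper closed subset of $\h$ and contains no fiber $X_t$. The fibers are smooth and connected, hence irreducible. So $\Pi$ is small. The other terminalizations are isomorphic to $\cX$ in codimension 1, so they are small too. By (ii), the cone $\cW$ satisfies the hypothesis of Theorem \ref{cone}. Thus $\cX$ is unirational. It dominates its source $F'$, so $F'$ is unirational.

All fixed points of $\cX$ lie in $X$. The set $\cX^+\cap X$ is open in $X$ and contains $F'$, and it consists of the points of $X$ whose limit lies in $F'$. Hence $F'=F$.

Let $U\subset F$ be a dense affine open set over which $p:\cX^+\to F$ is a product. Then $S=\cit[p^{-1}(U)]$ is a polynomial ring over $S_0=\cit[U]$ in variables of positive weight. Put $I=S_{>0}$, and let $t_1,\dots,t_r$ be linear coordinates on $\h$. They are homogeneous elements of $I$. Their classes in $I/I^2$ are linearly independent at every point of $U$, because $\cX\to\h$ is smooth. After shrinking $U$, we can complete them to a basis of $I/I^2$ by the classes of homogeneous elements $z_1,\dots,z_m\in I$, where $m=2n-\dim F$. By the graded Nakayama lemma, the $t_i$ and the $z_j$ generate $S$ over $S_0$. They are algebraically independent for reasons of dimension. So
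$$p^{-1}(U)\cong U\times\ait^m\times\h$$
over $\h$, and every $X_t$ contains $U\times\ait^m$ as an open subset.
\end{proof}

\begin{Cor}\label{poly}
There is a dominant morphism $\ait^{2n}\to W$. Equivalently, $R$ is a subalgebra of a polynomial ring in $2n$ variables.
\end{Cor}
\begin{proof}
Let $\varphi:\ait^N\dashrightarrow W$ be dominant. Choose homogeneous generators $f_j$ of $R$ of degrees $d_j\geq1$, and a common denominator $g$ of the functions $\varphi^*f_j$. The map $(x,s)\mapsto(sg(x))\cdot\varphi(x)$ pulls $f_j$ back to the polynomial $(sg)^{d_j}\varphi^*f_j$. It is therefore a dominant morphism $\ait^{N+1}\to W$. Its restriction to a general affine subspace of dimension $2n$ is still dominant.
\end{proof}

\section{The Gelfand--Kirillov problem}

We keep the notation of Section 3, and we now write $p:X^+\to F$ for the limit map of $X$.

\begin{Prop}\label{darboux}
For every sufficiently small dense affine open set $U\subset F$, there is an equivariant symplectic isomorphism
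$$p^{-1}(U)\cong T^*U\times M.$$
Here $\cit^*$ acts on the cotangent fibers with weight $\ell$, and $M$ is a symplectic vector space with weights strictly between $0$ and $\ell$.
\end{Prop}
\begin{proof}
Decompose $TX|_F=\bigoplus_{k\geq0}N_k$ by weights, so that $N_0=TF$. The form $\omega$ pairs $N_k$ perfectly with $N_{\ell-k}$. Hence $N_k=0$ for $k>\ell$ and $N_\ell\cong T^*F$. The sum $\bigoplus_{0<k<\ell}N_k$ is a graded symplectic vector bundle, so it is isomorphic to $U\times M$ over a small $U$.

Put $S=\cit[p^{-1}(U)]$ and $I=S_{>0}$. A graded $S_0$-linear section of $I\to I/I^2$ identifies $p^{-1}(U)$ equivariantly with the normal bundle $T^*U\times M$ of $U$. Let $\omega_0$ be the standard symplectic form of this product. The closed form $\delta=\omega-\omega_0$ has weight $\ell$ and has coefficients in $I$. The Euler vector field $E$ also has coefficients in $I$. So $\eta=\ell^{-1}\iota_E\delta$ has coefficients in $I^2$, and $d\eta=\delta$.

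We now use Moser's argument. Put $\omega_s=\omega_0+s\delta$. The function $\omega_s^n/\omega_0^n$ has weight 0 and equals 1 on $U$, so it equals 1 everywhere. The equation $\iota_{\xi_s}\omega_s=-\eta$ therefore defines a derivation $\xi_s$ of $S$ which is polynomial in $s$, has weight 0, and maps $S$ into $I^2$. It maps $I^j$ into $I^{j+1}$, while $S_k\cap I^{k+1}=0$. Hence the series of iterated integrals which solves
$$\frac{d}{ds}\phi_s^*=\phi_s^*\circ\xi_s,\qquad\phi_0^*=\mathrm{id},$$
is finite on each $S_k$. As $\xi_s$ is a derivation, the solution is a polynomial family of graded automorphisms of $S$. Finally
$$\frac{d}{ds}\phi_s^*\omega_s=\phi_s^*(d\iota_{\xi_s}\omega_s+\delta)=0,$$
so $\phi_1^*\omega=\omega_0$.
\end{proof}

If we forget the grading, then $M\cong T^*\ait^{n-\dim F}$. So $p^{-1}(U)\cong T^*B$, where $B=U\times\ait^{n-\dim F}$.

A {\em filtered quantization} of $R$ is a filtered algebra $A=\bigcup_{k\geq0}A_{\leq k}$ with $[A_{\leq i},A_{\leq j}]\subset A_{\leq i+j-\ell}$, together with an isomorphism $\gr A\cong R$ of graded Poisson algebras. It is a Noetherian domain, so it has a skew field of fractions.

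A {\em graded quantization} of a smooth symplectic $\cit^*$-variety $Z$ is an equivariant sheaf $\cQ$ of flat and complete $\cit[[h]]$-algebras, where $h$ has weight $\ell$, together with an equivariant Poisson isomorphism $\cQ/h\cQ\cong\0_Z$. Let $\cT$ be an equivariant $\cQ$-module, flat and complete over $\cit[[h]]$, such that $\cT/h\cT$ is a line bundle. We write $\Gamma_1(Z,\cT)$ for the direct sum of the weight spaces of $\Gamma(Z,\cT)$, taken modulo $h-1$. It is filtered by weight, and
\begin{equation}\label{gr}
\gr\Gamma_1(Z,\cT)=H^0(Z,\cT/h\cT)\quad\mbox{if }H^1(Z,\cT/h\cT)=0.
\end{equation}
We use four known facts.

\begin{itemize}
\item[(Q1)] Every filtered quantization of $R$ is isomorphic to $\Gamma_1(X,\cQ)$ for a graded quantization $\cQ$ of $X$ (\cite{Lo2}, Section 3).
\item[(Q2)] A graded quantization of $Z$ has a period in $H^2(Z,\cit)$, which is compatible with restriction to invariant open sets. If $H^1(Z,\0_Z)=H^2(Z,\0_Z)=0$, the period determines the quantization up to equivariant isomorphism (\cite{BK}; \cite{Lo1}, Section 2; \cite{BPW}, Section 3).
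\item[(Q3)] The quantization of a cotangent bundle by differential operators on half-forms is even, and so has period zero (\cite{Lo1}, Section 2).
\item[(Q4)] For every equivariant line bundle $L$ on $X$, there is an equivariant right $\cQ$-module $\cT$, flat and complete over $\cit[[h]]$, with $\cT/h\cT\cong L$ (\cite{BPW}, Section 5).
\end{itemize}

\begin{Prop}\label{frac}
For every filtered quantization $A$ of $R$ we have $\Frac A\cong\Frac D(B)$, where $D(B)$ is the ring of differential operators on $B$.
\end{Prop}
\begin{proof}
The right-hand side does not change when $U$ shrinks. The space $H^2(X,\cit)$ is spanned by the classes of finitely many line bundles (\cite{BPW}, Section 2.3). Shrink $U$ so that these bundles and $K_U$ are trivial on it, and put $V=p^{-1}(U)$. Then the map $H^2(X,\cit)\to H^2(V,\cit)=H^2(U,\cit)$ is zero.

Let $L$ be an ample equivariant line bundle on $X$. After replacing $L$ by a power, we find a homogeneous section $b$ which vanishes on $X\setminus V$ but not identically on $U$. On each fiber of $p$, the section $b$ is given by a homogeneous polynomial, whose degree does not depend on the fiber. This degree is 0, since $b|_U\neq0$. So after shrinking $U$ once more, we have $V=\{b\neq0\}$.

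Write $A=\Gamma_1(X,\cQ)$ by (Q1), and put $A'=\Gamma_1(V,\cQ)$. By (Q2), $\cQ|_V$ has period zero. The tensor product of the homogenized differential operators on $U$ with the homogenized Weyl algebra of $M$ gives another graded quantization of $V\cong T^*U\times M$. Its period is zero by (Q3), since $K_B$ is trivial. As $V$ is affine, these two quantizations are isomorphic. Hence $A'\cong D(B)$.

The restriction map $A\to A'$ is injective, because it induces the inclusion $R\subset\cit[V]$ on associated graded rings. So $\Frac A\subset\Frac A'$, and it remains to prove that $A'\subset\Frac A$. By induction on the filtration degree, it is enough to show that every non-zero homogeneous $g\in\cit[V]$ is the symbol of an element of $A'\cap\Frac A$.

Write $g=\sigma/b^k$ with $\sigma\in H^0(X,L^k)$ homogeneous. Let $\cT$ be a quantization of $L^k$ as in (Q4), and put $T=\Gamma_1(X,\cT)$ and $T'=\Gamma_1(V,\cT)$. Since $K_X$ is trivial and $W$ is affine, the relative vanishing theorem gives $H^1(X,L^k)=0$. By (\ref{gr}) we get
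$$\gr T=H^0(X,L^k)\subset\gr T'=b^k\,\cit[V].$$
In particular $T\subset T'$. Lift $b^k$ and $\sigma$ to elements $\beta$ and $s$ of $T$. The map $A'\to T'$, $\varphi\mapsto\beta\varphi$, is an isomorphism, because it is one on associated graded modules and the filtrations are bounded below. Thus $s=\beta\varphi$ for some $\varphi\in A'$ with symbol $g$. Moreover $sA$ and $\beta A$ are free $A$-modules, since $A'$ is a domain.

We have $\dim A_{\leq j}=cj^{2n}+O(j^{2n-1})$ for some $c>0$. The quotient $H^0(X,L^k)/b^kR$ is a finitely generated torsion $R$-module, so $\dim T_{\leq j}=cj^{2n}+O(j^{2n-1})$ with the same $c$. Therefore $T$ cannot contain the direct sum of $sA$ and $\beta A$. So $sa=\beta a'$ for some non-zero $a,a'\in A$, and $\varphi=a'a^{-1}$ lies in $\Frac A$.
\end{proof}

\begin{Thm}\label{gk}
The variety $X$ is symplectically birational to $T^*B$, where $B$ is a smooth unirational $n$-fold. Let $d$ be the degree of a dominant rational map $\ait^n\dashrightarrow B$. Then:

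(i) $\cit(X)$ is a Poisson subfield of index $d$ in $\cit(T^*\ait^n)$;

(ii) for every filtered quantization $A$ of $R$, there is an embedding $\Frac A\subset D_n$ for which $D_n$ has dimension $d$ as a right vector space over $\Frac A$.
\end{Thm}
\begin{proof}
The first assertion follows from Theorem \ref{main} and Proposition \ref{darboux}. A dominant map $\ait^n\dashrightarrow B$ is generically \'etale. It therefore induces a symplectic rational map $T^*\ait^n\dashrightarrow T^*B$ of the same degree, which gives (i).

For (ii), put $E=\cit(B)$ and $E'=\cit(\ait^n)$, and let $e_1,\dots,e_d$ be a basis of $E'$ over $E$. Derivations of $E$ extend uniquely to $E'$, so $D(E')=\bigoplus_je_jD(E)$. Consider the subspace
$$P=\bigoplus_je_j\Frac D(E)\subset\Frac D(E')=D_n.$$
Left multiplication by a non-zero element of $D(E')$ is an injective endomorphism of the finite-dimensional right $\Frac D(E)$-vector space $P$, so it is bijective. Hence $P=D_n$. By Proposition \ref{frac} we have $\Frac D(E)\cong\Frac A$.
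\end{proof}

\begin{Cor}\label{low}
Suppose that a torus $T$ acts on $X$, commuting with $\cit^*$ and preserving $\omega$, and that $\dim X^T\leq4$. Then $X$ is rational, and $\Frac A\cong D_n$ for every filtered quantization $A$ of $R$. In particular this holds whenever $\dim X\leq4$.
\end{Cor}
\begin{proof}
The torus preserves $F$. Apply Lemma \ref{bb} to the projective variety $F$ and a general one-parameter subgroup of $T$. It shows that $F$ is birational to $F'\times\ait^k$, where $F'$ is a component of $F^T$. The components of $X^T$ are symplectic and $F$ is isotropic, so $\dim F'\leq2$. By Theorem \ref{main}, $F'$ is unirational. It is then rational by the theorems of L\"uroth and Castelnuovo. So $F$ and $B$ are rational, and we can take $d=1$ in Theorem \ref{gk}.
\end{proof}

\begin{Exam}
Let $\g$ be a semi-simple Lie algebra with nilpotent cone $\mathcal N$, and let $S_e$ be the Slodowy slice at a nilpotent element $e$. The Springer resolution restricts to a conical symplectic resolution of $S_e\cap\mathcal N$. The central reductions of the finite W-algebra $U(\g,e)$ are filtered quantizations of $\cit[S_e\cap\mathcal N]$ (\cite{Pr1}). So their skew fields of fractions have finite index in a Weyl field, for every $\g$, every $e$ and every central character.
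\end{Exam}

\section{Examples}

\subsection{The Mukai flop}
Let $X=T^*\pit^n$ with $n\geq2$. Its two non-isomorphic structures of resolution of the minimal nilpotent orbit closure are described in \cite{FN}. Here $\cW$ is the cone of square matrices of size $n+1$ and rank at most 1, and the map to $\h$ is the trace. There are two small resolutions, and their limit maps send a matrix to its image and to its kernel. For $t\neq0$, these two maps identify $X_t$ with the complement of the incidence divisor in $\pit^n\times(\pit^n)^*$. A fiber of the second map projects isomorphically onto an affine chart of $\pit^n$. So in this case the construction recovers the big cell.

\subsection{A singularity with a unique resolution}
Let $W$ be the surface $xy=z^{2k}$, where $x,y,z$ have weights $k,k,1$. It has only one crepant resolution. The total space is
$$\cW=\Bigl\{xy=\prod_{i=1}^{2k}(z-t_i),\ \sum_it_i=0\Bigr\},$$
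and its small resolutions correspond to the orderings of the $t_i$. In each of them the source is the middle curve of the exceptional chain. If $I$ is the set of the first $k$ indices in the ordering, the limit map is
$$u_I=x\Big/\prod_{i\in I}(z-t_i).$$
For $I\neq J$ and general $t$, the quotient $u_I/u_J$ is a rational function of $z$ of degree $|I\setminus J|$. This number is also the degree of $(u_I,u_J):X_t\dashrightarrow\pit^1\times\pit^1$, and for opposite orderings it equals $k$. So two opposite fibrations need not give a birational parametrization, even when $X$ is rational.

\subsection{The limit of the method}
By \cite{Sa}, there is a finite group $G$ with a faithful representation $E_0$ such that $E_0/G$ is not stably rational. Put $E=E_0\oplus\cit$, and let $V$ be the quotient by $G$ of the cone of endomorphisms of $E$ of rank at most 1. The group $G$ acts generically freely on $\pit(E)$ and on $\pit(E^*)$. So the image and the kernel make $V$ birationally a vector bundle over $\pit(E)/G$ and over $\pit(E^*)/G$. The two resulting subfields of $\cit(V)$ meet in $\cit$, and Lemma \ref{chain} applies. But $V$ is stably birational to $E_0/G$, so it is not stably rational.

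The two small modifications of this cone are smooth at the general points of their sources. A positive answer to Question 1 along these lines would therefore have to use the smoothness of the resolutions at other points as well.

\end{document}
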